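# Energy Plateau of Kicked Rotor near Quantum Resonances at All Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kinetic energy of the quantum kicked rotor, detuned by $\kappa$ from a quantum resonance of any order $q$, saturates at the mean height $(\Pi+o(1))/|\kappa|$ and stays there forever. The constant $\Pi$ is expressed through classical oscillations in the quasienergy bands. The result holds for every kick strength outside a discrete set, and for all small $\kappa$ outside a set of measure smaller than any prescribed power. For $q\ge2$ the energy never exceeds $8\pi/|\kappa|$, with the same constant for all these kick strengths.

---

The quantum kicked rotor [1] is the basic example of a system in which interference stops classical chaotic diffusion. One period of its evolution is given by

$$U=e^{-iTA}\,e^{-ik\cos\theta},\qquad A=m^2/2,\quad m=-i\,d/d\theta, \tag{1}$$

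with kick strength $k>0$. We fix a smooth normalized state $\psi_0$ and put $\psi(t)=U^t\psi_0$. We study the energy $E(t)=\langle\psi(t),A\psi(t)\rangle$ and its mean $\bar E(t,\tau)=\tau^{-1}\sum_{s=0}^{\tau-1}E(t+s)$. At the *quantum resonances* $T=4\pi p/q$, with $p,q$ coprime, the energy generally grows as $rt^2$ [2].

Sokolov, Zhirov, Alonso and Casati [3] studied the vicinity $T=4\pi p/q+\kappa$ of such a point. They wrote the resonant map as a $\theta$-dependent unitary matrix and expanded a time-independent quasi-Hamiltonian in $\kappa$. Its first terms describe a regular motion which cuts off the quadratic growth, and their simulations showed a plateau of height proportional to $1/\kappa$. Pendulum approximations were later developed for the main resonances [4], and band and pseudoclassical descriptions for the higher ones [5].

All these descriptions are limited to finite times. As noted in [3], other resonances are dense in every interval of $\kappa$, so the expansion cannot converge. A state on the plateau may tunnel to distant momenta, and no order of the expansion tells whether it does. For infinite times, localization has been proved for small $k$ [6], and at all couplings for a nearest-neighbour version of the associated tight-binding model [7]. These theorems do not give the height of the plateau.

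In this paper we prove that for most $\kappa$ the plateau is permanent, near a resonance of any order, and we compute its height. The main tool for infinite times is a virial inequality for the motion of quasienergy levels with $\kappa$. The velocity of a level is its mean kinetic energy. The inequality shows that close levels rarely have different velocities, so that tunneling rarely changes the mean energy.

We first introduce the bands. The factor $D(m)=e^{-2\pi ipm^2/q}$ has period $Q$, where $Q=q/2$ if $4\mid q$ and $Q=q$ otherwise. Write $D(m)=\sum_l\gamma_le^{i\alpha_lm}$ with $\alpha_l=2\pi l/Q$ and $l$ taken modulo $Q$. The isometry $\iota:\psi\mapsto\Psi$, where $\Psi_a(\theta)=Q^{-1/2}\psi(\theta+\alpha_a)$, commutes with $m$ and satisfies $\iota U=\mathbb U\iota$. Here

$$\mathbb U=e^{-i\kappa A}M(\theta),\qquad M=G\,\mathrm{diag}\big(e^{-ik\cos(\theta+\alpha_a)}\big),\qquad G_{ab}=\gamma_{b-a}. \tag{2}$$

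(I) *For every $p/q$ there is a set $\mathcal K$, finite in each bounded interval, such that for $k\notin\mathcal K$ the matrix $M(\theta)$ has simple spectrum for all real $\theta$.*

For such $k$ we have $M=\sum_je^{-iw_j}\pi_j$, with analytic projectors $\pi_j(\theta)$ and bands $w_1<\dots<w_Q<w_1+2\pi$. The determinant shows that $\sum_jw_j$ is periodic, and hence so is every $w_j$. Let $\Omega=\max_j(\max w_j-\min w_j)$. For $q\ge2$ the sum is constant, and the ordering gives $\Omega\le2\pi(1-1/Q)$.

Let $c_j^\pm(\theta)$ be the mean kinetic energy of a classical particle of unit mass released at rest at $\theta$ in the potential $\pm w_j$. For an oscillating orbit it is a ratio of integrals between the turning points. We define

$$c_j^\pm(\theta)=\frac{\int|w_j(\theta)-w_j(\theta')|^{1/2}d\theta'}{\int|w_j(\theta)-w_j(\theta')|^{-1/2}d\theta'},\qquad \Pi_\pm=\sum_j\int_0^{2\pi}\|\pi_j\Psi_0\|^2\,c_j^\pm\,\frac{d\theta}{2\pi}, \tag{3}$$

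with $c_j^\pm=0$ on equilibria and separatrices. Our main result is the following.

(II) *Let $k\notin\mathcal K$ and $n\ge2$. There is a set $\mathcal G$ of detunings, whose complement in $[-\kappa_0,\kappa_0]$ has measure $O(\kappa_0^n)$, with the following property. For every $\delta>0$ there is $C_\delta$ such that, for all sufficiently small $\kappa\in\mathcal G$ and all $t\in\mathbb Z$,*

$$|\kappa|\,E(t)\le4\pi+2\Omega+\delta, \tag{4}$$

$$\big|\,|\kappa|\,\bar E(t,\tau)-\Pi_{\operatorname{sgn}\kappa}\big|\le\delta\qquad\text{for all }\tau\ge C_\delta|\kappa|^{-1/2}. \tag{5}$$

*For every sufficiently small $\kappa\ne0$, without exclusion, both bounds hold as long as $|t|+\tau\le|\kappa|^{-n}$.*

For $q\ge2$ this gives $E(t)\le8\pi/|\kappa|$ and $\Pi_\pm\le\Omega<2\pi$. The resonant growth rate is $r=\frac12\sum_j\int\|\pi_j\Psi_0\|^2w_j'^2\,d\theta/2\pi$, so $\Pi_\pm>0$ exactly when $r>0$. Guarneri [8] proved that no band is flat if $q\not\equiv2 \pmod 4$, and then $\Pi_\pm>0$ for every $\psi_0$. His theorem also shows that a dense set of detunings must be excluded in (II).

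The simplest resonances illustrate the result. For $q=1$ the only band is $k\cos\theta$. The isotropic state $\psi_0=1$ then gives

$$\Pi_\pm=\frac{2k}{\pi}\int_0^\pi\Big[\frac{\mathbf E}{\mathbf K}-\cos^2\frac\theta2\Big]d\theta,$$

where the complete elliptic integrals have modulus $\sin(\theta/2)$. For $q=2$ the eigenvalues of $M$ are $\pm1$, and $\Pi_\pm=0$. For $q=4$ the bands are, up to a constant, $\pm\arccos\big(\cos(k\cos\theta)/\sqrt2\big)$ [3], and they never touch. Thus $\mathcal K$ is empty in these three cases. It is not empty in general: for $q=3$ and $k=4\pi/3$, the matrix $M(0)$ is a multiple of $G$, which has a double eigenvalue.

We now prove (I) for $Q\ge3$, extending to degenerate eigenvalues the use of complex angles and minors of $G$ in [8]. We need the fact that

$$\det(G_{bb'})_{\,a\le b<a+\nu,\ \ a<b'\le a+\nu}\ne0\qquad(1\le\nu<Q). \tag{6}$$

Put $P=2pQ/q$ and $g=\gcd(P,Q)$. The shift $m\to m+1$ in the Fourier sum for $\gamma_l$ gives $\gamma_{l+P}=e^{2\pi ip/q+i\alpha_l}\gamma_l$. If $uP\equiv g\pmod Q$, iteration gives $\gamma_{l+g}=Ce^{iu\alpha_l}\gamma_l$ with $|C|=1$. Hence row $b-g$ of $G$ is row $b$ multiplied entrywise by $e^{iu\alpha_{b'}}$ and by a constant.

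If $q\not\equiv2\pmod4$, then $g=1$ and no $\gamma_l$ vanishes. Up to nonzero factors, (6) is then a Vandermonde determinant with distinct nodes. Otherwise $g=2$ and $D(m+Q/2)=-D(m)$, so $\gamma_l$ vanishes exactly for even $l$. In this case (6) splits by parity into two square Vandermonde blocks with distinct nodes.

For $z\in\mathbb C^2$ let $x$ be diagonal with entries $x_a=e^{-i(z_1\cos\alpha_a-z_2\sin\alpha_a)}$. At $z=k(\cos\theta,\sin\theta)$ the matrix $xG$ is similar to $M(\theta)$. Let $\Sigma$ be the analytic set of $(z,\lambda)$ with $\dim\ker(xG-\lambda)\ge2$. We claim that $\operatorname{Im}z$ is bounded on $\Sigma$.

Suppose instead that $\operatorname{Im}z=R(\cos\varphi,\sin\varphi)$ with $R\to\infty$ along a sequence in $\Sigma$. Then $\ln|x_b|=R\cos(\alpha_b+\varphi)$. Pass to a subsequence on which $\varphi$ and $R^{-1}\ln|\lambda|$ converge, the latter possibly to $\pm\infty$. A cosine takes each value at most twice. Hence there is an arc of sites $a,\dots,a+\nu$, with $0\le\nu<Q$, such that $x_b/\lambda\to0$ outside the arc and $x_b/\lambda\to\infty$ for $a<b<a+\nu$.

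The eigenspace contains a unit vector $\xi$ with $\xi_a=0$, and this vector satisfies $(G\xi)_b=(\lambda/x_b)\xi_b$. Any limit of these vectors is supported in $a<b\le a+\nu$, while its image under $G$ vanishes for $a\le b<a+\nu$. By (6) the limit is zero, which is a contradiction.

It follows that $\lambda$ is bounded on $\Sigma$ too. The plurisubharmonic function $|\operatorname{Im}z|^2-|z|^2/4$ therefore tends to $-\infty$ at infinity in $\Sigma$. On each irreducible component it attains a maximum and so is constant. The component is then compact, and hence a point. Thus $\Sigma$ is discrete, and we take for $\mathcal K$ the values of $|z|$ at its points with real $z$. This proves (I).

We turn to (II). The antiunitary map $\psi(\theta)\mapsto\overline{\psi(\pi-\theta)}$ preserves $E$ and reverses the signs of $T$ and of the bands. We may therefore assume $\kappa>0$, and we put $h=\sqrt\kappa$. The symbol $O(N^{-\infty})$ means a bound $C_lN^{-l}$ for every $l$, and likewise for $O(h^\infty)$. The constants never depend on the detuning, the time, the scale or the position.

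We shall also need the maps $U_\beta=e^{-i\beta m}U$. Denote by $1_{\dots}$ the projector on the indicated momenta. Conjugation by $e^{\pm m}$ gives

$$\|1_{m\ge x+R}\,U_\beta^t\,1_{m\le x}\|\le e^{k|t|\sinh1-R}, \tag{7}$$

together with its mirror image. The *truncation* of $U_\beta$ to an interval $\Lambda$ is obtained by replacing $\cos\theta$ with $1_\Lambda\cos\theta\,1_\Lambda$. By the power series of the kick, it differs from $U_\beta$ by $O(e^{-R})$ on the sites of $\Lambda$ at distance at least $R$ from its ends.

A *step* in $[x,x']$ is an operator $\Theta$ of norm at most 2 which is block diagonal with respect to $m<x$, $x\le m\le x'$ and $m>x'$, and equals 0 on the first block and 1 on the last. Its *leak* is $\|[U_\beta,\Theta]\|$.

Steps that work at different quasienergies can be glued. Let $f_i(U_\beta)=\sum_t\hat f_i(t)U_\beta^t$ be smooth real functions with $\sum f_i^2=1$, and let $\Theta_i$ be steps in $[x,x']$. Then there is a step in $[x-R,x'+R]$ with leak at most

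$$\sum_i\big\|[U_\beta,\Theta_i]f_i(U_\beta)\big\|+C\sum_{i,t}|\hat f_i(t)|\min\big(1,e^{k|t|\sinh1-R}\big). \tag{8}$$

Indeed, $\sum f_i\Theta_if_i$ has norm at most 2, and its commutator with $U_\beta$ is $\sum f_i[U_\beta,\Theta_i]f_i$. By (7), it differs from a step in the larger interval by at most a constant times the second sum.

The first steps come from semiclassics. Let $\beta=\kappa\sigma$ with $0\le\sigma\le Q$, and put $y=h(m+\sigma)$. Up to a phase, $U_\beta$ is represented by $\mathbb U=e^{-iy^2/2}M(\theta)$. For a smooth matrix symbol $a(\theta,y)$ put

$$\mathrm{Op}(a)\Psi=\sum_ma\big(\theta,h(m+\sigma)\big)\hat\Psi_me^{im\theta}.$$

We use two standard facts [9]. First, $\|\mathrm{Op}(a)\|\le\sup\|a\|+o(1)$. Second, $\mathrm{Op}(a)\mathrm{Op}(a')$ has the asymptotic expansion $\sum_l(-ih)^l\,\mathrm{Op}(\partial_y^la\,\partial_\theta^la')/l!$ in operator norm.

All our symbols are constant for large positive and for large negative $y$. So $e^{-iy^2/2}$ can be cut off at large $|y|$ with an error $O(h^\infty)$, and $\mathbb U$ enters the calculus with the leading symbol $u=e^{-iy^2/2}M$. Its eigenphases are $H_j=y^2/2+w_j$. The *shell* $Z_\epsilon$ is the set where some $H_j$ equals $\epsilon$ modulo $2\pi$. By (I), the curves of different bands in one shell are disjoint.

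Let $\chi$ be a scalar symbol that is locally constant near $Z_\epsilon$. We claim that for some arc $I$ around $\epsilon$, independent of $h$, the spectral projector $\mathsf P_I$ of $\mathbb U$ satisfies

$$[\mathbb U,\mathrm{Op}(\chi)]\,\mathsf P_I=O(h^\infty). \tag{9}$$

Take a bounded neighbourhood $\mathcal O$ of $\operatorname{supp}\nabla\chi$ whose closure misses $Z_\epsilon$. Let $a_0$ be a compactly supported symbol equal to $(u-e^{-i\epsilon})^{-1}$ on $\mathcal O$. If the scalar symbols $a,a_1$ are supported in $\mathcal O$, and $a_1=1$ near $\operatorname{supp}a$, then

$$\mathrm{Op}(a)=\mathrm{Op}(a_0)\mathrm{Op}(a)(\mathbb U-e^{-i\epsilon})+O(h)\,\mathrm{Op}(a_1)+O(h^\infty).$$

Multiply on the right by $\mathsf P_I$. The first term then has norm at most $(\sup\|a_0\|+1)|I|\,\|\mathrm{Op}(a)\mathsf P_I\|$, and for small $|I|$ it is absorbed in the left side. Iteration gives $\mathrm{Op}(a)\mathsf P_I=O(h^\infty)$. Every term in the expansion of the commutator is supported in $\operatorname{supp}\nabla\chi$, so (9) follows.

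Now put $w_*=(w_Q+w_1+2\pi)/2$. For $\epsilon'\equiv\epsilon\pmod{2\pi}$, the closed curve $y^2/2=\epsilon'-w_*(\theta)$, $y>0$, misses $Z_\epsilon$. Let $\chi$ rise from 0 to 1 in a thin neighbourhood of this curve. Then $\iota^*\mathrm{Op}(\chi)\iota$ is a step up to $O(h^\infty)$. Cover the circle of quasienergies by finitely many arcs on which (9) holds, and apply (8) with $R=h^{-1/2}$. Since $\epsilon'$ can be shifted by multiples of $2\pi$, for any $\mu,\delta>0$ we obtain a step with leak $O(h^\infty)$ in the region

$$m>0,\qquad\mu\le\kappa A\le\mu+2\pi+\Omega+\delta. \tag{10}$$

At $\beta=0$ we can add its mirror image. This gives an operator $\Xi$ that vanishes at small $|m|$, equals 1 at large $|m|$, and almost commutes with $U$. Hence $\Xi\psi(t)=O(h^\infty)$ for $|t|\le\kappa^{-n}$. Since $\|A\psi(t)\|\le C(1+t^2)$, for these times

$$\big\langle\psi(t),\,A\,1_{\kappa A>4\pi+2\Omega+\delta/2}\,\psi(t)\big\rangle=O(h^\infty), \tag{11}$$

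which implies (4).

Next we compute the height. Take $\delta\le1$, $\beta=0$ and $Y^2/2=4\pi+2\Omega+1$. For a given $\epsilon$, finitely many components $\Gamma$ of $Z_\epsilon$ meet the strip $|y|\le Y+1$. Each is invariant under the flow of its own $H_j$. It is either a periodic orbit, or consists of equilibria, where $y=0$, and orbits tending to them. In both cases all invariant probability measures on $\Gamma$ give $y^2/2$ the same mean $c_\Gamma$. Time averages therefore converge to $c_\Gamma$ uniformly on $\Gamma$. For large $S$, the derivative along the flow of $b_\Gamma=-\int_0^S(1-s/S)\,\frac12y(s)^2\,ds$ thus satisfies

$$|y^2/2-\dot b_\Gamma-c_\Gamma|<\delta\qquad\text{near }\Gamma.$$

Choose cutoffs $\chi_\Gamma$ with disjoint compact supports, equal to 1 near $\Gamma$ and to 0 near the rest of $Z_\epsilon$. Put $b=\sum\chi_\Gamma b_\Gamma$ and $e=\sum\chi_\Gamma c_\Gamma$. Take an arc around $\epsilon$ so short that (9) holds for $e$, and that within the strip all its shells lie in these neighbourhoods, each band in those of its own curves. With a finite cover by such arcs and a subordinate partition $\sum f_i^2=1$, define

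$$\mathfrak B=\sum_if_i(\mathbb U)\mathrm{Op}(b_i)f_i(\mathbb U),\qquad\mathfrak C=\sum_if_i(\mathbb U)\mathrm{Op}(e_i)f_i(\mathbb U).$$

By (9), $[\mathbb U,\mathfrak C]=O(h^\infty)$. The product expansion gives

$$h^{-1}\big(\mathbb U^*\mathrm{Op}(b)\mathbb U-\mathrm{Op}(b)\big)=\mathrm{Op}\big(y\,\partial_\theta b-iM^{-1}M'\,\partial_yb\big)+O(h),$$

and $\pi_j\,iM^{-1}M'\pi_j=w_j'\pi_j$. Next to a compactly supported symbol, $f_i(\mathbb U)$ can be replaced by $f_i(u)$ with error $o(1)$, as polynomial approximation of $f_i$ shows. At each point of the strip $f_i(u)$ involves at most one band. The leading symbol of $h^{-1}(\mathbb U^*\mathfrak B\mathbb U-\mathfrak B)+\mathfrak C$ there is therefore $\sum_{i,j}f_i(H_j)^2(\dot b_i+e_i)\pi_j$, which is within $\delta$ of $y^2/2$. Write $\langle\cdot\rangle_t$ for the expectation in $\iota\psi(t)$. For small $h$, whenever (11) holds,

$$\kappa E(t)=h^{-1}\big(\langle\mathfrak B\rangle_{t+1}-\langle\mathfrak B\rangle_t\big)+\langle\mathfrak C\rangle_t+O(\delta), \tag{12}$$

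with an absolute constant in $O(\delta)$.

As $h\to0$, the value $\langle\mathfrak C\rangle_0$ tends to

$$\sum_{i,j}\int\|\pi_j\Psi_0\|^2f_i(w_j)^2\,e_i(\theta,0)\,\frac{d\theta}{2\pi}.$$

If $f_i(w_j(\theta))\ne0$, the orbit through $(\theta,0)$ stays in one of the neighbourhoods, and $\dot b_i$ has zero mean along it. Hence $|e_i(\theta,0)-c_j^+(\theta)|\le\delta$, and so $\langle\mathfrak C\rangle_0=\Pi_++O(\delta)$. In an average over $\tau$ kicks, the first term of (12) contributes $O(1/h\tau)$. Since $\mathfrak C$ is conserved for polynomial times and $\delta$ is arbitrary, the last assertion of (II) is proved.

To pass to infinite times we need steps at all scales. We combine a single nonresonant box with a discrepancy bound, as is done for transport estimates in [10]. If $x\in Q\mathbb Z$, the momentum shift by $x$ transforms $U_\beta$ into

$$e^{-i(\beta x+\kappa x^2/2)}\,U_{\beta+\kappa x}, \tag{13}$$

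and likewise for truncations. Among any $2\pi/(Q\kappa)+1$ consecutive multiples $x$ of $Q$, one has $\beta+\kappa x\in[0,Q\kappa]$ modulo $2\pi$. By (10), every interval of $\kappa^{-2}$ sites therefore contains a step with leak $O(h^\infty)$, for every $\beta$.

Let $\kappa\in[\kappa_0,2\kappa_0]$ and $L_0=\lceil\kappa_0^{-n}\rceil$. Excluding a set of measure $O(1/L_0)$, we assume

$$\operatorname{dist}(l\kappa/2\pi,\mathbb Z)\ge1/(L_0l^2)\qquad(l\ge1). \tag{14}$$

*Then, for every $\beta$ and $L\ge L_0$, every interval of $L$ sites contains a step with leak $O(L^{-\infty})$.*

For $L\le L_0^{211}$ this has just been shown. By induction it suffices to deduce a leak $O(L^{-\infty})$ at length $L^{211}$ from a leak at most $L^{-5}$ at length $L\ge L_0$. Put

$$a_l=\max_{|t|\le L^4}\|1_{m>x+2lL}\,U_\beta^t\,1_{m\le x}\|.$$

Take a step $\Theta$ in $(x+(2l-1)L,\,x+2lL]$ and expand $[\Theta,U_\beta^t]$ into one-period commutators. With (7), this gives $a_l\le L^4(L^{-5}a_{l-1}+Ce^{-L})$. Hence $a_{\lfloor L/4\rfloor}=O(L^{-\infty})$, and the same holds to the left. So on states supported in $|m-x|\le L$, and for $|t|\le L^4$, the operator $U_\beta^t$ agrees up to $O(L^{-\infty})$ with the same power of its truncation to $\Lambda_x=[x-L^2,x+L^2]$.

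For $\beta=0$, the $2L^2+1$ eigenphases in the box $\Lambda_0$ leave a gap of length at least $3L^{-2}$. Let $\epsilon_*$ be its centre. Suppose that $x\in Q\mathbb Z$ and that the point $(\beta+\kappa x,\ \beta x+\kappa x^2/2)$ is within $L^{-6}$ of $(0,\epsilon-\epsilon_*)$ modulo $2\pi$. By (13), the box $\Lambda_x$ then has no eigenphase within $L^{-2}$ of $\epsilon$.

Such an $x$ occurs among any $X=L^{210}$ consecutive multiples of $Q$. Indeed, consider the exponential sums of these points with nonzero frequencies $|l_1|,|l_2|\le X^{1/8}$. For $l_2=0$ they are geometric, and are $O(X^{3/8})$ by (14). For $l_2\ne0$, van der Corput differencing with shifts up to $X^{1/4}$ leaves geometric sums of size $O(X^{7/8})$, and gives the bound $O(X^{15/16})$. By the Erdős–Turán–Koksma inequality [11], the discrepancy is $O(X^{-1/16}\ln^2X)=o(L^{-12})$, as required.

Now take a partition $\sum f_i^2=1$ into $O(L^2)$ functions, supported in arcs of length $L^{-2}$, with $l$-th derivatives $O(L^{2l})$. For each arc choose such a point $x_i$, at distance more than $L^5$ from the ends of the given interval. The function $f_i$ vanishes on the spectrum of the box $\Lambda_{x_i}$, and $\sum_{|t|>L^4}|\hat f_i(t)|=O(L^{-\infty})$. Consequently $f_i(U_\beta)1_{|m-x_i|\le L}=O(L^{-\infty})$. The commutator of $U_\beta$ with $\Theta_i=1_{m>x_i}$ is concentrated on these sites up to $O(e^{-L})$. The gluing (8) with $R=L^5$ completes the induction.

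We come to the virial inequality. Consider a unitary $d\times d$ family $U(\kappa)=e^{-i\kappa A}U(0)$ with Hermitian $A$. By Rellich's theorem [12] it has analytic eigenvalues $e^{-i\epsilon_a}$ and analytic orthonormal eigenvectors $\phi_a$. Differentiating the eigenvalue equation gives the Pechukas–Yukawa equations [13]

$$\epsilon_a'=v_a\equiv A_{aa},\qquad v_a'=\sum_{b\ne a}|A_{ab}|^2\cot\frac{\epsilon_a-\epsilon_b}{2}. \tag{15}$$

It also shows that $A_{ab}=0$ for distinct levels with the same eigenvalue, and such terms are omitted. For $\eta\le1$ define

$$\mathcal D=\sum_{a\ne b,\ |\epsilon_a-\epsilon_b|\le\eta}\big[(v_a-v_b)^2+|A_{ab}|^2\big],$$

where distances are taken on the circle. *On any interval of length at most 1,*

$$\int\mathcal D\,d\kappa\le4\eta\,d^2\big(2\|A\|+\|A\|^2\big). \tag{16}$$

The proof is modelled on interaction Morawetz estimates [14]. Let $\rho\ge0$ be an even continuous function on the circle with integral 1 and with $\rho\ge1/(4\eta)$ on $[-\eta,\eta]$. Let $s$ be the odd periodic function with $s'=\rho-1/2\pi$, so that $|s|\le1/2$. Put

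$$W=\sum_{a,b}s(\epsilon_a-\epsilon_b)(v_a-v_b),\qquad\Phi(\epsilon)=\sum_bs(\epsilon-\epsilon_b).$$

Then $|W|\le d^2\|A\|$, and by (15)

$$W'=\sum_{a,b}s'(\epsilon_a-\epsilon_b)(v_a-v_b)^2+\sum_{a\ne b}|A_{ab}|^2\cot\frac{\epsilon_a-\epsilon_b}2\,\big[\Phi(\epsilon_a)-\Phi(\epsilon_b)\big].$$

With $x=\epsilon_a-\epsilon_b\in[-\pi,\pi]$, the coefficient of $|A_{ab}|^2$ is $x\cot(x/2)$ times the mean of $\Phi'$ over the arc between the two levels. We have $0\le x\cot(x/2)\le2$, with $x\cot(x/2)\ge1$ for $|x|\le1$. Also $\Phi'(\epsilon)\ge\rho(\epsilon-\epsilon_b)-d/2\pi$. The coefficient is therefore always at least $-d/\pi$, and it is at least $1/(4\eta)-d/\pi$ when $|x|\le\eta$. Altogether $W'\ge\mathcal D/(4\eta)-d^2\|A\|^2$, and integration gives (16).

Let $N_i=2^{i+6}L_0$ for $i\ge0$, and let $U_i$ be the truncation of $U$ to $[-N_i,N_i]$. Apply (16) in this box with $\eta_i=N_i^{-9}$. It shows that $\mathcal D\le N_i^{-2}$ outside a set of $\kappa$ of measure $O(1/N_i)$. We define $\mathcal G\cap[\kappa_0,2\kappa_0]$ by these conditions, for all $i$, together with (14). The excluded measure is $O(\kappa_0^n)$. Summation over dyadic intervals gives the bound stated in (II).

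For $\kappa\in\mathcal G$, the compression of $A-v_a$ to the levels within $\eta_i/2$ of $\epsilon_a$ has Hilbert–Schmidt norm at most $1/N_i$. Let $\xi$ be a vector in the box with $\|\xi\|\le3$. Suppose that $(U_i-e^{-i\epsilon})\xi=O(N_i^{-\infty})$ for some $\epsilon$ within $\eta_i/4$ of $\epsilon_a$. Then $\xi$ lies in the span of those levels up to $O(N_i^{-\infty})$, and so

$$|\langle\xi,(A-v_a)\xi\rangle|\le\|\xi\|^2/N_i+O(N_i^{-\infty}). \tag{17}$$

Define the *velocity operator* $B_i$ as $\sum_av_a|\phi_a\rangle\langle\phi_a|$ in the box and as $A$ outside. It commutes with $U_i$. Let $F_i(v)$ be its spectral projector on $[0,v]$.

A step relates velocity to position. Suppose that $U$ has a step in $[x,x']\subset[1,N_i/2]$ with leak $O(N_i^{-\infty})$, and form $\Xi$ as before. The vectors $\Xi\phi_a$ and $(1-\Xi)\phi_a$ satisfy the hypothesis of (17), and they are supported in $|m|\ge x$ and $|m|\le x'$ respectively. So the first is $O(N_i^{-\infty})$ if $v_a\le x^2/2-1$, and the second is $O(N_i^{-\infty})$ if $v_a\ge x'^2/2+1$. There are only $2N_i+1$ levels, and hence

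$$1_{|m|>x'}F_i(x^2/2-1)=O(N_i^{-\infty}),\qquad1_{|m|<x}\big[1-F_i(x'^2/2+1)\big]=O(N_i^{-\infty}). \tag{18}$$

Use a step in $[N_i/8,N_i/4]$. An eigenvector $\phi$ of either $U_i$ or $U_{i+1}$, with velocity $v\le N_i^2/200$, is then concentrated in $|m|\le N_i/4$. It is thus an eigenvector of the other truncation up to $O(N_i^{-\infty})$. Consider a level of that other truncation, with velocity $v'$. If the two eigenphases are more than a quarter of its $\eta$ apart, the overlap with $\phi$ is $O(N_i^{-\infty})$. If they are closer, (17) gives $|v-v'|\le2/N_i$. Hence, for $v\le N_i^2/200$,

$$\big[1-F_{i+1}(v+2/N_i)\big]F_i(v)=O(N_i^{-\infty}),\qquad\big[1-F_i(v+2/N_i)\big]F_{i+1}(v)=O(N_i^{-\infty}). \tag{19}$$

We now go up from scale $i$ to any scale $l$ by the first relation, apply $U_l^t$, which commutes with $F_l$, and come down by the second. The shifts of $v$ add up to at most $8/N_i$, and the errors to $O(N_i^{-\infty})$, uniformly in $l$ and $t$. Since $U_l^t\to U^t$ strongly as $l\to\infty$, we obtain the conservation law

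$$\sup_{t\in\mathbb Z}\big\|\big[1-F_i(v+8/N_i)\big]\,U^t\,F_i(v)\big\|=O(N_i^{-\infty})\qquad(v\le N_i^2/200-1). \tag{20}$$

It remains to apply (20) to $\psi_0$. A step in $[N_i/64,N_i/32]$ and the second relation (18) place $\psi_0$ in the range of $F_i(N_i^2/2000)$, up to $O(N_i^{-\infty})$. By (20) and the first relation (18), with the step in $[N_i/8,N_i/4]$, we get $1_{|m|>N_i}\psi(t)=O(N_i^{-\infty})$ for all $t$. Summing over $i$, the momenta $|m|>N_0$ never carry more energy than $O(h^\infty)$.

At $i=0$ we repeat this argument with two steps from (10), replacing $\delta$ there by $\delta'=\delta/8$. The step with $\mu=\delta'$ bounds the velocities present in $\psi_0$ by $(2\pi+\Omega+2\delta')/\kappa+1$. By (20), this bound grows by less than 1 at any time. The step with $\mu=2\pi+\Omega+3\delta'$ then confines $\psi(t)$ to $\kappa A\le4\pi+2\Omega+4\delta'$, up to $O(h^\infty)$. Thus (11), and with it (4) and (12), hold for all $t$.

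Finally, put $\tau_0=N_0^{13}$. In the box, the average of $U_0^{-s}AU_0^s$ over $\tau_0$ kicks equals $B_0+O(1/N_0)$. Indeed, close pairs of levels contribute at most $\sqrt{\mathcal D}$ in Hilbert–Schmidt norm, and the other matrix elements acquire a factor of modulus at most $\pi/(\eta_0\tau_0)$. By (11), $U$ and $U_0$ act on $\psi(t)$ in the same way for $\tau_0$ kicks, up to $O(h^\infty)$. Hence

$$\bar E(t,\tau_0)=\langle\psi(t),1_{|m|\le N_0}B_0\,\psi(t)\rangle+O(1/N_0).$$

By (20), applied with $t$ and with $-t$, the distributions of $B_0$ in $\psi(t)$ and in $\psi_0$ agree up to a shift $8/N_0$ and an error $O(h^\infty)$. So $\bar E(t,\tau_0)=\bar E(0,\tau_0)+O(1/N_0)$ for every $t$. Since $\mathfrak C$ is conserved for $\tau_0$ kicks, (12) now gives

$$\langle\mathfrak C\rangle_t=\kappa\bar E(t,\tau_0)+O(\delta)=\kappa\bar E(0,\tau_0)+O(\delta)=\Pi_++O(\delta)$$

for all $t$. Averaging (12) over any $\tau\ge C_\delta/h$ kicks yields (5), and (II) is proved.

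In conclusion, the energy plateau near a quantum resonance, which the quasi-Hamiltonian of [3] describes for a finite time, persists forever for most detunings. Its height is given by the classical band motion (3), and for $q\ge2$ the coefficient of $1/|\kappa|$ is bounded independently of $p$, $q$ and $k$. We have not tracked how small $\kappa$ must be in terms of $k$ and $q$, so the estimates of the resonance widths in [3] remain unproved. The discrete set of kick strengths at which bands touch is also left open.

---

[1] G. Casati, B.V. Chirikov, J. Ford, and F.M. Izrailev, Lecture Notes in Physics **93**, 334 (1979).

[2] F.M. Izrailev and D.L. Shepelyansky, Theor. Math. Phys. **43**, 553 (1980).

[3] V.V. Sokolov, O.V. Zhirov, D. Alonso, and G. Casati, arXiv:chao-dyn/9907033; see also arXiv:chao-dyn/9912009.

[4] S. Wimberger, I. Guarneri, and S. Fishman, Nonlinearity **16**, 1381 (2003).

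[5] I. Guarneri and L. Rebuzzini, arXiv:0805.2040; L. Rebuzzini, I. Guarneri, and R. Artuso, arXiv:0811.1156; Z. Zou and J. Wang, arXiv:2401.15823.

[6] J. Bourgain, Ann. of Math. **156**, 249 (2002); S. Jitomirskaya, arXiv:math-ph/0304044, Sec. 8.

[7] Y. Shi and L. Wen, arXiv:2611.18320.

[8] I. Guarneri, arXiv:0902.3896, Theorem 1. His primitive resonances at zero quasimomentum are those with $q\not\equiv2\pmod4$ here.

[9] M. Zworski, *Semiclassical Analysis* (AMS, 2012), Chaps. 4 and 5.

[10] R. Han and S. Jitomirskaya, arXiv:1607.08576; S. Jitomirskaya and W. Liu, arXiv:2104.13145.

[11] L. Kuipers and H. Niederreiter, *Uniform Distribution of Sequences* (Wiley, 1974).

[12] T. Kato, *Perturbation Theory for Linear Operators* (Springer, 1976), Chap. II.

[13] P. Pechukas, Phys. Rev. Lett. **51**, 943 (1983); T. Yukawa, Phys. Rev. Lett. **54**, 1883 (1985). For unitary maps see F. Haake, *Quantum Signatures of Chaos* (Springer).

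[14] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, Comm. Pure Appl. Math. **57**, 987 (2004).
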